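# Ricci curvature along the Kähler–Ricci flow is bounded in every $L^p$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Tian and Zhang proved a uniform $L^4$ bound for the Ricci curvature along the Kähler–Ricci flow on a Fano $n$-fold. They identified an $L^p$ bound with $p>n$ as the central issue in their regularity theory. We prove such a bound for every $p<\infty$ and every $n$, and we show that the scalar curvature is uniformly Lipschitz. The same conclusions hold on minimal manifolds of general type, and on unit balls in any noncollapsed compact Kähler–Ricci flow with bounded scalar curvature.

## 1. Introduction

### The problem and earlier results

Along the normalized Kähler–Ricci flow on a Fano manifold of complex dimension $n$, Perelman bounded the scalar curvature $R$ uniformly [SeT]. Tian and Zhang [TZ1, Theorem 1.2] showed that the Hamilton–Tian conjecture follows from
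$$\sup_{t\ge0}\int_M|\mathrm{Ric}|^p\,dg_t<\infty\quad\text{for some }p>n. \tag{1.1}$$
They called the verification of (1.1) "the central issue". The conjecture was later proved by other methods, by Chen–Wang [CW] and Bamler [Ba1], but those proofs do not give (1.1).

To my knowledge, the best estimates valid in all dimensions are the following.

* The Ricci curvature is bounded in $L^4$, on Fano manifolds [TZ1] and on minimal models [TZ2]. This gives (1.1) for $n\le3$.
* On noncollapsed Ricci flows with bounded scalar curvature, $|\mathrm{Ric}|\le C/r$, where $r$ is the curvature radius [BZ]. With [Ba1] this gives $L^p$ bounds for $p<4$.
* At finite-time singularities of the Kähler–Ricci flow, Jian and Song [JS] recently proved $|R|\le C/(T-t)$.

### Results

**Theorem A.** *Let $\tilde\omega(t)$, $t\ge0$, be a family of Kähler metrics on $M$ solving one of the following.*

1. *$\partial_t\tilde\omega=\tilde\omega-\mathrm{Ric}(\tilde\omega)$, where $M$ is Fano and $\tilde\omega(0)\in2\pi c_1(M)$.*
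2. *$\partial_t\tilde\omega=-\tilde\omega-\mathrm{Ric}(\tilde\omega)$, where $M$ is projective and $K_M$ is nef and big.*

*Then there are $c,C>0$ such that, for all $t\ge0$,*
$$\int_M\exp\big(c\log^2(1+|\mathrm{Ric}|)\big)\,\tilde\omega^n\le C,\qquad \sup_M|\nabla R|\le C .$$
*In particular $\sup_t\|\mathrm{Ric}\|_{L^p}<\infty$ for every $p<\infty$, and (1.1) holds in all dimensions.*

The last sentence follows from $py\le cy^2+p^2/4c$. The proof uses no structure theory of limit spaces. It therefore also completes, in all dimensions, the approach to the Hamilton–Tian conjecture proposed in [TZ1].

The next theorem makes no assumption on the manifold or the Kähler class. Let $\mu[g,\tau]$ be Perelman's entropy, and set
$$r(x,t)=\sup\{r\le1:\ |\mathrm{Rm}|(\cdot,t)<r^{-2}\text{ on }B(x,t,r)\}.$$

**Theorem B.** *Let $(M,g_t)_{t\in[-2,0]}$ be a compact Kähler–Ricci flow of complex dimension $n$. Suppose that, for some $A\ge1$,*
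$$|R|\le A,\qquad \inf_{0<\tau\le4}\mu[g_{-2},\tau]\ge-A. \tag{1.2}$$
*Then there are $c,C>0$, depending only on $n$ and $A$, such that for every $x\in M$:*

* *(a) $|\mathrm{Ric}|(x,0)\le\exp\big(C\sqrt{1+|\log r(x,0)|}\big)$;*
* *(b) $\int_{B(x,0,1)}\exp\big(c\log^2(1+|\mathrm{Ric}|)\big)\,dg_0\le C$;*
* *(c) $|\nabla R|(x,0)\le C$.*

Thus the bound $C/r$ improves to $C_\delta r^{-\delta}$ for every $\delta>0$.

**Corollary C.** *Let $(M,g_t)_{t\in[0,T)}$, $T<\infty$, be a compact Kähler–Ricci flow with $|R|\le A/(T-t)$. By [JS, Theorem 1.1] such an $A$ always exists. Then, for all $x$, $t$ and $p<\infty$,*
$$|\nabla R|\le\frac{C}{(T-t)^{3/2}},\qquad \Big(\frac1{|B|}\int_{B}|\mathrm{Ric}|^p\,dg_t\Big)^{1/p}\le\frac{C_p}{T-t},$$
*where $B=B(x,t,\sqrt{T-t})$.*

I do not prove an $L^\infty$ bound for the Ricci curvature, and I do not treat collapsing immortal flows.

### Method and credit

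The scheme is that of Liu and Simon [LS]. From a hypothesis on $R$, they derive a space-time integral bound for $\mathrm{Ric}$ on parabolic regions that *breaks the scale*. They combine it with an $L^2$ bound for $\mathrm{Rm}$ and the heat inequality for $\sqrt{\epsilon+|\mathrm{Ric}|^2}$ to get pointwise control. We prove a scale-breaking estimate with almost the best possible power, namely (4.1) below, and use it with the same two ingredients.

The estimate comes from a decay theorem for one-forms on an arbitrary closed Ricci flow, Proposition 3.1. Jian and Song [JS] already measure one-forms modulo closed forms against the conjugate heat kernel, and they use the Hodge heat flow and hypercontractivity. Their improvement step passes to limiting shrinkers.

The new step here is to follow the *dual* flow of divergence-free vector fields. Yano's integral formula [Y] then gives the sharp decay rate, up to an error controlled by Perelman's entropy. This is a quantitative parabolic relative of the fact that subquadratic harmonic functions are pluriharmonic on Calabi–Yau manifolds of maximal volume growth [CH, Ch]. In Section 5, holonomy is removed by Dirichlet approximation, as in Donaldson–Sun [DS].

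## 2. Preliminaries

Let $\partial_tg=-2\mathrm{Ric}$ on a closed manifold $M$ of real dimension $m$. On tensors we use the metric-compatible time derivative given by
$$\nabla_tV=\partial_tV-\mathrm{Ric}(V),\qquad\nabla_t\alpha=\partial_t\alpha+\alpha\circ\mathrm{Ric}$$
on vector fields and one-forms. Put $\square=\nabla_t-\Delta$, where $\Delta$ is the rough Laplacian. Bochner's formula gives $\square\,dh=d\,\square h$ for functions $h$.

Let $H(x,t;y,t')$ be the heat kernel, and let $P_{t',t}$ be the heat propagator from time $t'$ to time $t$. Fix a base point $(x,t)$. On the time slice $t-\tau$ we have the probability measure
$$d\nu_\tau=H(x,t;\cdot,t-\tau)\,dg_{t-\tau}=(4\pi\tau)^{-m/2}e^{-f}dg_{t-\tau}.$$
Write $\|\cdot\|_{p,\tau}$ for the $L^p(\nu_\tau)$ norm on that slice, and set
$$I_\tau[F]=I^{x,t}_\tau[F]=\int_0^\tau\!\!\int_MF(\cdot,t-\sigma)\,d\nu_\sigma\,d\sigma .$$
Duhamel's formula reads
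$$F(x,t)=\int F\,d\nu_\tau+I_\tau[\square F]. \tag{2.1}$$

We use the following facts.

**Entropy** [Pe, HN]. Put $S=\mathrm{Ric}+\nabla^2f-g/2\tau$. The pointed entropy satisfies
$$\mathcal W_{x,t}(\tau)=-\int_0^\tau2\sigma\|S\|_{2,\sigma}^2\,d\sigma,\qquad \mathcal W_{x,t}(\tau)\ge\mu[g_{t-\tau},\tau]. \tag{2.2}$$
Also $\mu[g_t,T-t]$ is nondecreasing in $t$, and $\inf_{0<\tau\le T}\mu[g,\tau]>-\infty$ for each fixed metric $g$ and $T<\infty$.

**Hypercontractivity** [Ba2, Theorem 12.1], a consequence of the log-Sobolev inequality of [HN]. If $u\ge0$ and $\square u=0$, then
$$\|u\|_{2,\tau/3}\le\|u\|_{4/3,\tau}. \tag{2.3}$$

**Two heat estimates.** We have
$$|\nabla P_{t',t}F|\le(t-t')^{-1/2}\sup|F|, \tag{2.4}$$
because $2(t-t')|\nabla u|^2+u^2$ is a subsolution when $\square u=0$. If $R\ge-A$ and $F\ge0$, then differentiating in $t$ gives
$$\int P_{t',t}F\,dg_t\le e^{A(t-t')}\int F\,dg_{t'}. \tag{2.5}$$

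**Scalar curvature.** Suppose $|R|\le a$. Apply (2.1) to $\square R=2|\mathrm{Ric}|^2$ and to $\square R^2=4R|\mathrm{Ric}|^2-2|\nabla R|^2$. This gives
$$I_\tau[|\mathrm{Ric}|^2]\le a,\qquad I_\tau[|\nabla R|^2]\le3a^2. \tag{2.6}$$

**Kähler conventions.** Let $\rho=\mathrm{Ric}(J\cdot,\cdot)$ be the Ricci form, and put $g=2\omega(\cdot,J\cdot)$. Then $\partial_t\omega=-\rho$ is the Ricci flow above. Set $d^cu=-\frac12du\circ J$, so that $dd^c=i\partial\bar\partial$. We have
$$\Delta u=\mathrm{tr}_\omega dd^cu,\qquad R=\mathrm{tr}_\omega\rho,\qquad \square\,d^cu=d^c\square u .$$
Forms carry the full tensor norm, so $|\rho|=|\mathrm{Ric}|$.

Throughout, $L(\tau)=\sqrt{1+|\log\tau|}$ for $0<\tau\le1$. Since $L\ge1$, constant factors can be absorbed into $e^{CL(\tau)}$.

## 3. A decay estimate for one-forms

In this section $(M,g_t)_{t\in[-1,0]}$ is any closed Ricci flow. The base point is $(x,0)$, and we assume $\mathcal W_{x,0}(1)\ge-Y$.

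**Proposition 3.1.** *Let $\alpha$ be a smooth time-dependent one-form with*
$$\|\alpha\|_{2,1}^2+I_1[|\square\alpha|^2]\le\Gamma^2 .$$
*Then, for $0<\tau\le1$,*
$$I_\tau[|d\alpha|^2]\le18\,\Gamma^2\,\tau\,(1+|\log\tau|)\,e^{\sqrt{18Y|\log\tau|}}.$$
*In particular $I_\tau[|d\alpha|^2]\le\Gamma^2\tau\,e^{C(Y)L(\tau)}$.*

We argue by duality. Write $H=H(x,0;\cdot,\cdot)$. Let $X$ be a smooth vector field at time $-\tau_0$, where $0<\tau_0\le1$. Solve the linear parabolic equation
$$-\nabla_tV=\Delta V-RV,\qquad V(-\tau_0)=HX,$$
backwards to time $-1$, and extend $X$ by $X=V/H$.

Since $\partial_t\,dg=-R\,dg$, integration by parts shows that every time-dependent one-form $\beta$ satisfies
$$\frac d{dt}\int\beta(V)\,dg_t=\int(\square\beta)(V)\,dg_t. \tag{3.1}$$
Note that $\int\beta(V)\,dg_{-\tau}=\int\beta(X)\,d\nu_\tau$.

**Lemma 3.2.** *If $\operatorname{div}V=0$ at time $-\tau_0$, then for $\tau_0\le\tau\le1$,*
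$$\tau\|X\|_{2,\tau}^2\le3\,\tau_0\|X\|_{2,\tau_0}^2\,e^{\sqrt{18Y\log(\tau/\tau_0)}}.$$

*Proof.* **Step 1: $V$ stays divergence-free.** Let $h$ solve the heat equation with arbitrary smooth data at time $-\tau$. Then $\square\,dh=0$, so $\int dh(V)\,dg_t$ is constant by (3.1). It vanishes at time $-\tau_0$. Hence $\operatorname{div}V=0$ at time $-\tau$. Equivalently,
$$\operatorname{div}_fX:=\operatorname{div}X-X(f)=0 .$$

**Step 2: energy identity.** The equations for $V$ and $H$ give
$$-\nabla_tX=\Delta X-2\nabla_{\nabla f}X,\qquad \partial_\tau(H\,dg)=\Delta H\,dg .$$
Therefore
$$\begin{aligned}\frac d{d\tau}\|X\|_{2,\tau}^2&=\int\Big(H\Delta|X|^2+2\langle\nabla H,\nabla|X|^2\rangle+|X|^2\Delta H-2H|\nabla X|^2\Big)dg\\&=-2\|\nabla X\|_{2,\tau}^2.\end{aligned} \tag{3.2}$$

**Step 3: Yano's formula.** Commuting derivatives gives
$$\operatorname{div}_f(\nabla_XX)=\nabla_jX^k\nabla_kX^j+X(\operatorname{div}_fX)+(\mathrm{Ric}+\nabla^2f)(X,X).$$
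Integrate against $\nu_\tau$ and use Step 1:
$$\int(\mathrm{Ric}+\nabla^2f)(X,X)\,d\nu_\tau=-\int\nabla_jX^k\nabla_kX^j\,d\nu_\tau\le\|\nabla X\|_{2,\tau}^2 .$$
Put $E(\tau)=\tau\|X\|_{2,\tau}^2$. Since $\mathrm{Ric}+\nabla^2f=S+g/2\tau$, equation (3.2) yields
$$E'(\tau)\le-2\tau\int S(X,X)\,d\nu_\tau\le2\tau\|S\|_{2,\tau}\|X\|_{4,\tau}^2. \tag{3.3}$$

**Step 4: if $\tau\ge3\tau_0$, then $\|X\|_{4,\tau}\le\|X\|_{2,\tau/3}$.** Solve $\square\beta=0$ with an arbitrary smooth one-form as data at time $-\tau$. By Kato's inequality and the maximum principle, $|\beta|$ is at most the heat solution with initial value $|\beta(-\tau)|$. So (3.1) and (2.3) give
$$\int\beta(X)\,d\nu_\tau=\int\beta(X)\,d\nu_{\tau/3}\le\|\beta\|_{2,\tau/3}\|X\|_{2,\tau/3}\le\|\beta\|_{4/3,\tau}\|X\|_{2,\tau/3}.$$
The claim follows from the duality of $L^4$ and $L^{4/3}$.

**Step 5: Gronwall's inequality.** For $\tau\le3\tau_0$, equation (3.2) gives $E(\tau)\le3E(\tau_0)$. For $\tau\ge3\tau_0$, inequality (3.3) and Step 4 give
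$$E'(\tau)\le6\|S\|_{2,\tau}E(\tau/3).$$
Thus $E^*(\tau)=\max_{[\tau_0,\tau]}E$ satisfies
$$E^*(\tau)\le3E(\tau_0)+6\int_{\tau_0}^\tau\|S\|_{2,\sigma}E^*(\sigma)\,d\sigma .$$
By Cauchy–Schwarz and (2.2),
$$\int_{\tau_0}^\tau\|S\|_{2,\sigma}\,d\sigma\le\Big(\frac Y2\log\frac\tau{\tau_0}\Big)^{1/2}.$$
Gronwall's inequality finishes the proof. ∎

*Proof of Proposition 3.1.* Fix $\tau_0\in(0,1]$ and put
$$\Theta=\tau_0(1+|\log\tau_0|)e^{\sqrt{18Y|\log\tau_0|}}.$$
At time $-\tau_0$, solve $\operatorname{div}(H\nabla h)=\operatorname{div}(H\alpha^\sharp)$. Put $X=(\alpha-dh)^\sharp$ and $D=\|X\|_{2,\tau_0}$. Then $HX$ is divergence-free, and we extend $X$ backwards as above. By (3.1), Cauchy–Schwarz and Lemma 3.2,
$$\begin{aligned}D^2&=\int\alpha(X)\,d\nu_{\tau_0}=\int\alpha(X)\,d\nu_1+\int_{\tau_0}^1\!\!\int(\square\alpha)(X)\,d\nu_\sigma\,d\sigma\\&\le\Gamma\Big(\|X\|_{2,1}^2+\int_{\tau_0}^1\|X\|_{2,\sigma}^2\,d\sigma\Big)^{1/2}\le\Gamma D\sqrt{3\Theta}.\end{aligned}$$
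Hence $D^2\le3\Gamma^2\Theta$.

Now extend $h$ forwards by the heat equation, and put $\beta=\alpha-dh$ on $[-\tau_0,0]$. Then $d\beta=d\alpha$ and
$$\square|\beta|^2=-2|\nabla\beta|^2+2\langle\beta,\square\alpha\rangle .$$
Since $\int_0^{\tau_0}\|\square\alpha\|_{2,\sigma}\,d\sigma\le\sqrt{\tau_0}\,\Gamma$, this identity gives $\|\beta\|_{2,\sigma}\le D+\sqrt{\tau_0}\,\Gamma$ for $\sigma\le\tau_0$. By (2.1) it then gives
$$2I_{\tau_0}[|\nabla\beta|^2]\le D^2+2(D+\sqrt{\tau_0}\,\Gamma)\sqrt{\tau_0}\,\Gamma\le2D^2+3\tau_0\Gamma^2\le9\Gamma^2\Theta .$$
Finally, $|d\beta|^2\le4|\nabla\beta|^2$. ∎

## 4. The scale-breaking estimate and Theorem A

For a flow on $[-2,0]$, consider the estimate
$$I^{x,t}_\tau[|\mathrm{Ric}|^2]\le\tau\,e^{BL(\tau)}\qquad\text{for all }x\in M,\ t\in[-1,0],\ \tau\in(0,1]. \tag{4.1}$$
For comparison, the scale-invariant bound is $C/\tau$, bounded scalar curvature gives $C$, and bounded Ricci curvature would give $C\tau$.

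**Lemma 4.1.** *Suppose a closed Ricci flow on $[-2,0]$ satisfies $|R|\le A$ and (4.1). Then, with $c,C$ depending only on $m,A,B$, we have $|\nabla R|(\cdot,0)\le C$ and*
$$\int_M\exp\big(c\log^2(1+|\mathrm{Ric}|)\big)\,dg_0\le C\,\mathrm{Vol}(M,g_0)+C\int_{-1}^0\!\int_M|\mathrm{Rm}|^2\,dg_t\,dt .$$

*Proof.* Put $t_k=-2^{-k}$ and $F_k=R(t_{k+1})-P_{t_k,t_{k+1}}R(t_k)$. By (2.1) and (4.1),
$$0\le F_k(y)=2I^{y,t_{k+1}}_{2^{-k-1}}[|\mathrm{Ric}|^2]\le C2^{-3k/4}.$$
Moreover,
$$P_{t_N,0}R(t_N)=P_{-1,0}R(-1)+\sum_{k<N}P_{t_{k+1},0}F_k .$$
By (2.4), the gradient of the right side is at most $A+C\sum_k2^{-k/4}$. The left side converges uniformly to $R(0)$ as $N\to\infty$. This proves the gradient bound.

Next, $\square\mathrm{Ric}=\mathrm{Rm}*\mathrm{Ric}$, so $\phi=\sqrt{1+|\mathrm{Ric}|^2}$ satisfies $\square\phi\le C|\mathrm{Rm}||\mathrm{Ric}|$. Put
$$G(x)=1+I_1^{x,0}[|\mathrm{Rm}|^2].$$
Apply (2.1) to $\phi$ on $[-\sigma,0]$ and average over $\sigma\in(0,\tau)$. Cauchy–Schwarz and (4.1) give
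$$\begin{aligned}\phi(x,0)&\le\tau^{-1}I_\tau[\phi]+C\,I_\tau[|\mathrm{Rm}||\mathrm{Ric}|]\\&\le1+e^{BL(\tau)/2}\big(1+C\sqrt{\tau G(x)}\big).\end{aligned}$$
Choose $\tau=1/G(x)$. Then $1+|\mathrm{Ric}|(x,0)\le\exp\big(C\sqrt{1+\log G(x)}\big)$, that is,
$$\exp\big(C^{-2}\log^2(1+|\mathrm{Ric}|(x,0))\big)\le e\,G(x).$$
Integrate in $x$ and use (2.5). ∎

### Proof of Theorem A

It suffices to prove the estimates at times $t_0\ge\log4$. All constants below are independent of $t_0$.

**The Fano case.** Put
$$\omega(t)=(1-t)\,\tilde\omega\big(t_0-\log(1-t)\big).$$
This solves $\partial_t\omega=-\rho$ on $[1-e^{t_0},0]\supset[-2,0]$, starting from $e^{t_0}\tilde\omega(0)$. By (2.2), monotonicity and scale invariance,
$$\mathcal W_{x,t}(1)\ge\inf_{0<\tau\le1}\mu[\tilde g_0,\tau]\qquad\text{for }t\in[-1,0].$$

Choose $v$ with $dd^cv=\omega-(1-t)\rho$. Perelman's estimates [SeT] give $|R|+|\nabla v|\le C$ on $[-2,0]$. Since $\partial_t\rho=dd^cR$ and $\Delta v=n-(1-t)R$,
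$$dd^c\partial_tv=-(1-t)\,dd^cR=dd^c\Delta v .$$
So $\square v$ is constant in space. Hence $\alpha=d^cv$ satisfies
$$\square\alpha=0,\qquad|\alpha|\le C,\qquad|\mathrm{Ric}|\le|d\alpha|+C .$$
Proposition 3.1, applied at each base point in $M\times[-1,0]$, gives (4.1).

**The general type case.** Put
$$\omega(t)=(4+t)\,\tilde\omega\big(t_0+\log(1+t/4)\big),\qquad t\in[-3,0].$$
Again $\partial_t\omega=-\rho$. Since $K_M$ is semi-ample, there is a form $\chi\ge0$ in $-2\pi c_1(M)$ that is a multiple of the pullback of a Fubini–Study form by a pluricanonical map.

Choose a volume form $\Omega$ with $dd^c\log\Omega=\chi$. Put $u=\log(\omega^n/\Omega)$ and $q=\mathrm{tr}_\omega\chi$. Then
$$dd^cu=-\rho-\chi,\qquad\square u=q .$$
The estimates of Z. Zhang [ZZ] and Song–Tian [SoT], including the parabolic Schwarz lemma, give
$$|R|+|\nabla u|+q\le C,\qquad\square q\le C-C^{-1}|\nabla q|^2 .$$
By (2.1), $I_1[|\nabla q|^2]\le C$. So $\alpha=d^cu$ satisfies
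$$|\alpha|\le C,\qquad I_1[|\square\alpha|^2]\le C,\qquad|\mathrm{Ric}|\le|d\alpha|+C .$$

It remains to bound the entropy. Unit balls of $\tilde\omega(t)$ have volume uniformly bounded below ([W]; see also [GPSS]). The non-inflating estimate [Ba2, Theorem 8.1] bounds the volume of a ball of fixed radius about $(x,t)$ by $Ce^{\mathcal N}$, where
$$\mathcal N=\tfrac12\int_0^2\mathcal W_{x,t}(\sigma)\,d\sigma$$
is the Nash entropy. Since $\mathcal W_{x,t}$ is nonpositive and nonincreasing, we get $\mathcal W_{x,t}(1)\ge2\mathcal N\ge-C$ for $t\in[-1,0]$. Proposition 3.1 again gives (4.1).

**Conclusion.** In both cases $R$ and the classes $[\omega(t)]$ are bounded. The Chern–Weil identities of Apte and Calabi give
$$\int_M|\mathrm{Rm}|^2dg_t\le C\int_MR^2dg_t+C\big|c_1^2\cdot[\omega]^{n-2}\big|+C\big|c_2\cdot[\omega]^{n-2}\big|\le C,$$
where the Chern terms are absent if $n=1$. Lemma 4.1 now proves the theorem. ∎

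## 5. Proof of Theorem B

In general no Ricci potential with bounded gradient is given. Instead we build an approximate primitive of $\rho$ from a section of $K_M^{-\ell}$. In this section $m=2n$, and constants depend only on $n$ and $A$ unless indicated.

### 5.1 Known facts

Under (1.2), the following hold for $x\in M$ and $t\in[-1,0]$.

* **(F1) Volume bounds** [Pe, ZQ]. For $a\le1$, we have $C^{-1}a^m\le|B(x,t,a)|\le Ca^m$. Consequently, for $D\ge1$, the ball $B(x,t,D)$ is covered by $e^{CD}$ balls of radius $1/2$. By the Cheeger–Gromov–Taylor estimate, the injectivity and convexity radii at $(x,t)$ are at least $c\,r(x,t)$.
* **(F2) Gaussian bound** [BZ]. We have $H(x,0;y,-1)\le C\exp(-d_{-1}(x,y)^2/C)$.
* **(F3) Backward pseudolocality** [BZ]. With $r=r(x,t)$, we have $|\mathrm{Rm}|\le Cr^{-2}$ on $B(x,t,cr)\times[t-c^2r^2,t]$.
* **(F4) Curvature radius** [Ba1, Theorem 1.7]. We have $\int_{B(x,t,1/2)}r(\cdot,t)^{-3}\,dg_t\le C$.

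**Lemma 5.1.** *Assume (1.2). Let $t\in[-1,0]$, $r=r(x,t)$ and $0<\tau\le cr^2$. Then*
$$|\mathrm{Ric}|^2(x,t)\le\tau^{-1}I_\tau^{x,t}[|\mathrm{Ric}|^2]+Cr^{-6}\tau .$$

*Proof.* By (F3) and Shi's estimates, $|\mathrm{Rm}|\le Cr^{-2}$ and $|\nabla\mathrm{Rm}|\le Cr^{-3}$ on a backward parabolic neighborhood of size comparable to $r$.

Take a time-independent cutoff $0\le\zeta\le1$ supported there, with $\zeta(x)=1$ and $r|\nabla\zeta|+r^2|\nabla^2\zeta|\le C$ at time $t$. These bounds persist throughout the neighborhood, because the metric and its Christoffel symbols change at rates at most $Cr^{-2}$ and $Cr^{-3}$.

Hence $|\square(\zeta|\mathrm{Ric}|^2)|\le Cr^{-6}$. Apply (2.1) on $[t-\sigma,t]$ and average over $\sigma\in(0,\tau)$. ∎

If in addition $|R|\le\epsilon^2\le1$, take $\tau=c\epsilon r^3$ and use (2.6). This gives
$$|\mathrm{Ric}|^2\le C\epsilon\,r^{-3}\quad\text{on }M\times[-1,0]. \tag{5.1}$$

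### 5.2 An almost parallel section

Give $K_M^{-\ell}$ the metric and connection induced by $g_t$. Its curvature is $-i\ell\rho$. From now on the base point is $(x,0)$.

**Lemma 5.2.** *There are $\ell_0\in\mathbb N$, $\Lambda\ge1$ and $\epsilon_0\in(0,1]$ with the following property. Suppose (1.2) holds and $|R|\le\epsilon_0^2$. Then for each $x$ there are $\ell\in\{1,\dots,\ell_0\}$ and a smooth section $s_0$ of $K_M^{-\ell}$ such that, at time $-1$,*
$$|s_0|\le1,\qquad|\nabla s_0|\le\Lambda,\qquad\int\big(1-|s_0|^2+|\nabla s_0|^2\big)\,d\nu_1\le\tfrac18 .$$

*Proof.* We work at time $-1$.

**Cutting off.** The function $r$ is 1-Lipschitz. Choose smooth functions $\zeta_1,\zeta_2:M\to[0,1]$ such that:

* $\zeta_1=1$ on $B(x,D)$, $\operatorname{supp}\zeta_1\subset B(x,2D)$, and $|\nabla\zeta_1|\le2/D$;
* $\zeta_2=1$ on $\{r\ge2\delta\}$, $\zeta_2=0$ on $\{r\le\delta\}$, and $|\nabla\zeta_2|\le2/\delta$.

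Put $\zeta=\zeta_1\zeta_2$. By (F1) and (F4), the set $\{r<2\delta\}\cap B(x,2D)$ has volume at most $C(D)\delta^3$. With (F2), this gives
$$\int(1-\zeta^2+|\nabla\zeta|^2)\,d\nu_1\le\nu_1\big(M\setminus B(x,D)\big)+8D^{-2}+C(D)\delta .$$
By (F1) and (F2), the first term on the right tends to zero uniformly as $D\to\infty$. Fix $D$, and then $\delta$, so that the right side is at most $1/100$. Both depend only on $n$ and $A$.

**Local frames.** Let $U=\operatorname{supp}\zeta$. Choose $\delta'=c\delta$ so that, for $y\in U$, the ball $B(y,2\delta')$ is a strongly convex normal ball contained in $\{r\ge\delta/2\}$. Let $y_1,\dots,y_N$ be a maximal $\delta'$-separated subset of $U$. Then $N\le C$ by (F1).

Put $B_j=B(y_j,2\delta')$. On a neighborhood of $U$, take a partition of unity $\psi_j$ subordinate to the $B_j$, with $|\nabla\psi_j|\le C$.

By (5.1), $|\rho|\le C\sqrt{\epsilon_0}$ on $B_j$. Radial parallel transport from $y_j$ therefore gives a unit section $e_j$ of $K_M^{-1}$ over $B_j$ with $|\nabla e_j|\le C\sqrt{\epsilon_0}$. Each nonempty intersection $B_j\cap B_k$ is convex. So there is a constant $z_{jk}\in U(1)$ with
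$$|e_j-z_{jk}e_k|\le C\sqrt{\epsilon_0}\quad\text{on }B_j\cap B_k .$$

**Removing the holonomy.** Let $\kappa>0$. Apply the pigeonhole principle to the powers of the point $(z_{jk})$ in a torus of dimension at most $N^2$. This gives $1\le\ell\le\ell_0(n,A,\kappa)$ with $|z_{jk}^\ell-1|\le\kappa$ for all $j,k$. Hence
$$|e_j^\ell-e_k^\ell|\le\kappa+C\ell_0\sqrt{\epsilon_0}.$$
Put $\hat s=\sum_j\psi_je_j^\ell$. On $U\cap B_k$,
$$\hat s-e_k^\ell=\sum_j\psi_j(e_j^\ell-e_k^\ell),\qquad\nabla\hat s=\sum_jd\psi_j\otimes(e_j^\ell-e_k^\ell)+\sum_j\psi_j\nabla e_j^\ell .$$
Thus on $U$ we have $|\hat s|\le1$ and
$$1-|\hat s|^2+|\nabla\hat s|\le C(\kappa+\ell_0\sqrt{\epsilon_0}).$$
Choose $\kappa$, which fixes $\ell_0$, and then $\epsilon_0$, so that the right side is at most $1/100$. Then $s_0=\zeta\hat s$ has the required properties. ∎

### 5.3 Evolving the section

The operator $\nabla_t$ commutes with $J$, so it induces a metric-compatible time derivative on $K_M^{-\ell}$.

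**Lemma 5.3.** *If $s$ is a section of $K_M^{-\ell}$ with $\square s=0$, then $|\square\nabla s|\le2\ell\,|\mathrm{Ric}||\nabla s|$.*

*Proof.* Let $e$ be a local holomorphic frame of $K_M^{-1}$, and put $h=|e|^2$. Then $\partial_t\log h=-R$, and the unit frame $e/\sqrt h$ is $\nabla_t$-parallel. In its $\ell$-th power the connection is $d-i\ell a$, where $a=-d^c\log h$.

We have $da=\rho$. By the contracted Bianchi identity,
$$\partial_ta_k=(d^cR)_k=\nabla_j\rho_{jk}.$$
With $F=-i\ell\rho$, it follows that
$$\begin{aligned}\nabla_t\nabla_ks&=\nabla_k\nabla_ts+\mathrm{Ric}_{kj}\nabla_js+(\nabla_jF_{jk})s,\\ \Delta\nabla_ks&=\nabla_k\Delta s+\mathrm{Ric}_{kj}\nabla_js+(\nabla_jF_{jk})s+2F_{jk}\nabla_js .\end{aligned}$$
Subtracting gives $\square\nabla_ks=-2F_{jk}\nabla_js$. ∎

**Proposition 5.4.** *Put $\epsilon=\min\{\epsilon_0,(64\ell_0\Lambda^2)^{-1}\}$. If (1.2) holds and $|R|\le\epsilon^2$, then for all $x\in M$ and $\tau\in(0,1]$,*
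$$I_\tau^{x,0}[|\mathrm{Ric}|^2]\le\tau e^{CL(\tau)}.$$

*Proof.* **Step 1: bounds for the section.** Solve $\square s=0$ on $[-1,0]$ with initial value $s_0$ from Lemma 5.2. Then
$$\square|s|^2=-2|\nabla s|^2,\qquad\square|\nabla s|^2\le-2|\nabla^2s|^2+4\ell|\mathrm{Ric}||\nabla s|^2. \tag{5.2}$$
In particular $|s|\le1$.

By (2.6), $I_\tau[|\mathrm{Ric}|]\le\epsilon$ for $\tau\le1$ at every base point in $M\times[-1,0]$. Let $Q=\max_{M\times[-1,0]}|\nabla s|^2$. Formula (2.1) at a maximum point gives $Q\le\Lambda^2+4\ell\epsilon Q$. Hence $Q\le2\Lambda^2$.

Integrating (5.2) against the measures $\nu_\sigma$ based at $(x,0)$ now gives
$$I_1[|\nabla^2s|^2]\le\Lambda^2,\qquad\|\nabla s\|_{2,\sigma}^2\le\|\nabla s_0\|_{2,1}^2+8\ell\epsilon\Lambda^2 .$$
Consequently
$$|s|^2(x,0)=\|s_0\|_{2,1}^2-2I_1[|\nabla s|^2]\ge1-\tfrac14-16\ell\epsilon\Lambda^2\ge\tfrac12 .$$
Multiply $s$ by a constant so that $w=|s|^2$ satisfies $w(x,0)=1$. Then $|s|$, $|\nabla s|$ and $I_1[|\nabla^2s|^2]$ are all at most $C$.

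**Step 2: the approximate primitive.** Put $\alpha=-\ell^{-1}\operatorname{Im}\langle\nabla s,s\rangle$, so that $|\alpha|\le C$. Since the curvature is $-i\ell\rho$,
$$|d\alpha-w\rho|\le2|\nabla s|^2\le C .$$
By the product rule and Lemma 5.3,
$$|\square\alpha|\le\ell^{-1}\big(|\square\nabla s||s|+2|\nabla^2s||\nabla s|\big)\le C(|\mathrm{Ric}|+|\nabla^2s|).$$
Hence $I_1[|\square\alpha|^2]\le C$. Also $\mathcal W_{x,0}(1)\ge\mu[g_{-2},2]\ge-A$. Proposition 3.1 yields
$$I_\tau[w^2|\mathrm{Ric}|^2]\le\tau e^{CL(\tau)}. \tag{5.3}$$

**Step 3: removing the weight.** Put $\phi=(1-w)^2$. By Step 1,
$$\phi(x,0)=0,\qquad|\square\phi|\le C,\qquad|\nabla\phi|^2\le C\phi .$$
So (2.1) gives $\int\phi\,d\nu_\sigma\le C\sigma$, and hence $I_\tau[|\nabla\phi|^2]\le C\tau^2$.

Now apply (2.1) to $\phi R$, using
$$\square(\phi R)=2\phi|\mathrm{Ric}|^2+R\,\square\phi-2\langle\nabla\phi,\nabla R\rangle .$$
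With (2.6), this gives
$$2I_\tau[\phi|\mathrm{Ric}|^2]\le C\tau+2\,I_\tau[|\nabla\phi|^2]^{1/2}I_\tau[|\nabla R|^2]^{1/2}\le C\tau. \tag{5.4}$$
Since $1\le2w^2+2\phi$, estimates (5.3) and (5.4) prove the proposition. ∎

### 5.4 Conclusion

*Proof of Theorem B.* Put $\lambda=\min\{1/2,\epsilon^2/A\}$, with $\epsilon$ as in Proposition 5.4. For $t_0\in[-1,0]$, consider the flow $\lambda^{-1}g_{t_0+\lambda t}$, $t\in[-2,0]$. It has $|R|\le\epsilon^2$. It also satisfies (1.2), because for $0<\tau\le4$,
$$\mu[g_{t_0-2\lambda},\lambda\tau]\ge\mu[g_{-2},\lambda\tau+t_0-2\lambda+2]\ge-A .$$
Apply Proposition 5.4 and scale back. This proves (4.1) for $\tau\le\lambda$. For $\lambda\le\tau\le1$, estimate (4.1) follows from (2.6) after increasing $B$.

Part (c) now follows from Lemma 4.1.

For (a), apply Lemma 5.1 with $r=r(x,0)$ and $\tau=cr^6$:
$$|\mathrm{Ric}|^2(x,0)\le e^{BL(cr^6)}+C\le e^{C'L(r)} .$$

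For (b), part (a) gives $\exp\big(c\log^2(1+|\mathrm{Ric}|)\big)\le e/r$ at time $0$, for small $c$. Integrate this using (F1) and (F4). ∎

*Proof of Corollary C.* It suffices to consider $t\ge2T/3$. Put $\lambda=T-t$. The flow $\lambda^{-1}g_{t+\lambda t'}$, $t'\in[-2,0]$, has $|R|\le A$. By monotonicity, its entropy in (1.2) is at least $\inf_{0<\tau\le2T}\mu[g_0,\tau]$. Apply Theorem B and (F1), and scale back. ∎
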